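\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\bigl[\!\bigl[#1\bigr]\!\bigr]}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\title{\textbf{A dimension-free Davie theorem and non-existence of flows for stochastic heat equations}}
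\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation
\[
dX_t=(AX_t+B(t,X_t))\,dt+dW_t,
\]
where $W$ is a cylindrical Wiener process on a Hilbert space $H$ and $B$ is a bounded Borel function with values in $H$. For every initial condition and almost every path of the noise, we prove that it has exactly one solution, adapted or not. Here $A$ is any nonpositive diagonal operator, including $A=0$; no trace, compactness or decay condition is imposed. Thus Davie's uniqueness theorem (2007) holds regardless of dimension, and it applies to stochastic heat equations in every space dimension. We also show that the flow of solutions does not survive in this generality. For the heat equation in dimension $d\ge2$ we construct a bounded drift such that, almost surely, some initial conditions have uncountably many solutions.
\end{abstract}

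\section{Introduction}

We study the uniqueness problem for stochastic evolution equations
\begin{equation}\label{SDE}
dX_t=(AX_t+B(t,X_t))\,dt+dW_t,\qquad X_0=x.
\end{equation}
Here $W$ is a cylindrical Wiener process on a separable Hilbert space $H$, the operator $A\le0$ is diagonal in an orthonormal basis, and $B$ is a bounded Borel function with values in $H$. The solution may live in a space larger than $H$. The main example is the heat equation on the torus $\T^d$,
\begin{equation}\label{SHE}
\frac{\partial u}{\partial t}=\frac12\Delta u+Q^{1/2}F(t,u)+Q^{1/2}\dot W,
\end{equation}
where $\dot W$ is space-time white noise, $Q$ is a covariance operator, and $F$ is a bounded Borel map into $L^2(\T^d)$. We show that for almost every path of the noise \eqref{SDE}, regarded as a deterministic equation, has exactly one solution. We also show that the exceptional set of paths cannot in general be chosen independently of $x$.

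Most of what is known about \eqref{SDE} concerns adapted solutions. Gy\"ongy and Pardoux \cite{GP} proved strong well-posedness of \eqref{SHE} on an interval, for $Q=I$ and a local drift $b(u(t,z))$ with $b$ bounded and measurable; see \cite{ABLM} for distributional $b$. For general drifts, Da Prato and Flandoli \cite{DF} treated H\"older continuous $B$. Da Prato, Flandoli, Priola and R\"ockner \cite{DFPR} treated bounded Borel $B$, for almost every initial condition, assuming that $(-A)^{-1+\eps}$ has finite trace for some $\eps>0$. Recently Anzeletti, Butkovsky, Gerencs\'er and Shaposhnikov \cite{ABGS} obtained strong uniqueness for coloured noise and H\"older drifts that need not take values in the range of $Q^{1/2}$.

One can ask for more, namely that the equation have only one solution once the path of the noise is fixed. This is called \emph{path-by-path uniqueness} \cite{Fl}. It rules out solutions that use the future of the noise, and it is strictly stronger than uniqueness among adapted solutions \cite{SW}. A related question is whether the solutions form a flow, defined for all initial conditions on one event of full probability.

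In $\R^n$ both questions have positive answers for bounded Borel drifts. Strong uniqueness is due to Zvonkin \cite{Zv} and Veretennikov \cite{Ve}, and path-by-path uniqueness to Davie \cite{Da}. Shaposhnikov \cite{Sh} derived Davie's theorem, for all initial conditions at once, from the H\"older flow of Fedrizzi and Flandoli \cite{FF}. In infinite dimensions the closest results are the following two. Butkovsky and Mytnik \cite{BM} proved path-by-path uniqueness and constructed a continuous flow for the heat equation on $\R$ with a local drift $b(u)$. Wresch \cite{Wr} proved path-by-path uniqueness for \eqref{SDE} under several conditions, among them that $A^{-1}$ has finite trace and that the $k$-th component of $B$ is bounded by $\exp(-e^{k^\gamma})$ for some $\gamma>6$.

All these proofs of path-by-path uniqueness count the possible values of the difference of two solutions, through a union bound or through Kolmogorov's criterion. For \eqref{SDE} with $A=0$ these values range over a ball of $H$, which has no finite net. We measure information instead. A random vector of norm $\delta$, observed through Gaussian noise of variance $\tau$, carries at most $\delta^2/(2\tau)$ units of information, whatever the dimension. This is enough for a shift of the noise path to change a time average by an amount of order $\delta$ at any single scale $\tau$, and our counterexample is built on this effect. The main point of the uniqueness proof is that one shift cannot do so at many scales at once.

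Several ingredients come from elsewhere. The reduction by Girsanov's theorem, the use of open sets of small measure and the final logarithmic Gronwall argument follow Davie \cite{Da}. Gaussian perturbation of a parameter as a substitute for nets is the PAC-Bayesian method; see \cite{CG}. Revealing a Gaussian process through a channel of increasing precision is stochastic localization \cite{El,EM}. The inequality that sums the scales is modelled on the converse theorem for the Gaussian broadcast channel \cite{Be,GWSV}.

\section{Main results}\label{S:MR}

We identify $H$ with $\ell^2$, with norm $|\cdot|$ and basis $(e_k)$, and embed it in $E=\R^{\N}$ with the product topology. Fix \emph{arbitrary} numbers $\lambda_k\ge0$. Let $\Lambda=-A$ be the diagonal operator with these entries and let $S_t=e^{-t\Lambda}$. Let $W^k$ be independent Brownian motions on $(\Omega,\mathcal F,\P)$, and put
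\[
V_t=(V^k_t)_{k\in\N},\qquad V^k_t=\int_0^te^{-\lambda_k(t-r)}\,dW^k_r .
\]
For fixed $\omega$, a \emph{solution} with initial condition $x\in E$ is any $X\in C([0,1];E)$ such that
\begin{equation}\label{mild}
X_t=S_tx+\int_0^tS_{t-r}B(r,X_r)\,dr+V_t(\omega),\qquad t\in[0,1].
\end{equation}
By rescaling, the results below hold on any bounded time interval.

\begin{Theorem}\label{T:uniq}
Let $B\colon[0,1]\times E\to H$ be Borel with $|B|\le M$, and let $x\in E$. There is a set $\Omega'=\Omega'(B,x)$ with $\P(\Omega')=1$ such that the following holds.
\begin{enumerate}[label={\arabic*$)$}]
\item For $\omega\in\Omega'$ equation \eqref{mild} has exactly one solution $X(\omega)$. The process $X$ is adapted to the completed filtration of $W$.
\item There is $\sigma=\sigma(M)>0$, and for each $\omega\in\Omega'$ there is $\delta_0(\omega)>0$, such that every solution $Y$ whose initial condition $y\in x+H$ satisfies $|y-x|\le\delta\le\delta_0(\omega)$ obeys
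\[
\sup_{t\le1}|Y_t-X_t(\omega)|\le\exp\bigl(-(\log(1/\delta))^{\sigma}\bigr).
\]
\end{enumerate}
\end{Theorem}

In particular, strong existence and pathwise uniqueness hold for every initial condition.

\begin{proof}[Sketch of the proof]
By Girsanov's theorem we may compare an arbitrary solution with $V$ itself. In Section~\ref{S:prep} we encode the difference $D$ by its dyadic increments and apply Theorem~\ref{T:smooth} below to all of them. This shows that $\ell=\log(1/|D|)$ decreases at a rate at most $C\ell\log\ell$. Since $\int^\infty d\ell/(\ell\log\ell)=\infty$, the difference cannot leave zero.
\end{proof}

Part 2) says that the solution is almost surely stable at each given initial condition. The next theorem shows that it need not be stable, or even unique, at all initial conditions simultaneously. A function on $[0,1]\times E$ is called \emph{smooth cylindrical} if it depends on finitely many coordinates of $z\in E$, has finitely many nonzero components, and is bounded and continuous together with all its $z$-derivatives.

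\begin{Theorem}\label{T:noflow}
Let $\gamma\in[0,1)$ and suppose that $\lambda_k\le C_0k^{(1-\gamma)/(1+\gamma)}$ for all $k$. There is a Borel drift $B$ with $|B|\le1$ and
\[
|B(t,z+v)-B(t,z)|\le2|v|^\gamma,\qquad t\in[0,1],\ z\in E,\ v\in H,
\]
such that $B(t,\cdot)$ is smooth cylindrical for every $t$ and the following holds.
\begin{enumerate}[label={\arabic*$)$}]
\item Almost surely, every neighbourhood of $0$ in $H$ contains an initial condition for which \eqref{mild} has uncountably many solutions.
\item Let $X^x$ be the solution given by Theorem~\ref{T:uniq}. For every modification of the family $(X^x)_{x\in H}$, the map $x\mapsto X^x$ from $H$ to $C([0,1];E)$ is almost surely discontinuous.
\end{enumerate}
\end{Theorem}

For $A=0$ this applies to every $\gamma<1$. For the Laplacian in dimension $d\ge2$ it applies to $\gamma\le(d-2)/(d+2)$. In particular, Theorem~\ref{T:uniq} cannot be obtained from a continuous flow as in \cite{Sh}.

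\begin{Corollary}\label{C:heat}
Let $d\ge1$, $L^2=L^2(\T^d)$ and $Q=(1-\Delta)^{-\varrho}$, where $\varrho\ge0$ and $\varrho>d/2-1$.
\begin{enumerate}[label={\arabic*$)$}]
\item For every bounded Borel $F\colon[0,1]\times L^2\to L^2$ and every $u_0\in L^2$, almost surely \eqref{SHE} has exactly one mild solution in $C([0,1];L^2)$ starting from $u_0$.
\item If $d\ge2$, there is a bounded Borel $F$ such that, almost surely, some $u_0\in L^2$ has uncountably many mild solutions.
\end{enumerate}
\end{Corollary}

\begin{proof}
Let $(\phi_k)$ be an orthonormal eigenbasis of $-\frac12\Delta$, with nondecreasing eigenvalues $\lambda_k\le C(d)k^{2/d}$. In the coordinates $z_k=\langle u,Q^{-1/2}\phi_k\rangle$, the space $L^2$ is a Borel subset of $E$ containing $H$. Equation \eqref{SHE} becomes \eqref{mild} with $B=(\langle F,\phi_k\rangle)_k$, extended by zero outside $L^2$. The condition on $\varrho$ makes $V$ continuous in $L^2$, so every solution of \eqref{mild} starting in $L^2$ is continuous in $L^2$. Apply Theorem~\ref{T:uniq}, and Theorem~\ref{T:noflow} with $\gamma=0$.
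\end{proof}

The main tool is a smoothing estimate that is uniform over an infinite-dimensional ball of time-dependent shifts.

\begin{Definition}
Let $I$ be an interval and $\K$ a separable Hilbert space. A strongly measurable family of linear maps $L_t\colon\K\to H$, $t\in I$, is \emph{admissible} if for all $\kappa\in\K$
\[
\sup_{t\in I}|L_t\kappa|\le|\kappa|,\qquad \int_I|\Lambda^{1/2}L_t\kappa|^2\,dt\le|\kappa|^2 .
\]
\end{Definition}

If $A=0$, constant shifts ($\K=H$ and $L_t$ the identity) form an admissible family.

\begin{Theorem}\label{T:smooth}
There is an absolute constant $C$ with the following property. Let $I=[a,a+h]$ with $0<h\le a$, let $(L_t)_{t\in I}$ be admissible, and let $\delta>0$.
\begin{enumerate}[label={\arabic*$)$}]
\item For every Borel $f\colon I\times E\to H$ with $|f|\le1$ there is a random variable $K$ with $\E\exp(K^2/C)\le2$ such that almost surely
\begin{equation}\label{smooth}
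\Bigl|\int_I\bigl(f(t,V_t+L_t\kappa)-f(t,V_t)\bigr)\,dt\Bigr|\le K\delta\sqrt h\qquad\text{for all }|\kappa|\le\delta .
\end{equation}
\item Let $\nu$ be the law of $(t,V_t)$, where $t$ is uniform on $I$ and independent of $V$. If $U\subset I\times E$ is open and $\nu(U)\le e^{-R}$ with $R>0$, then
\begin{equation}\label{open}
\E\sup_{|\kappa|\le\delta}\frac1h\int_I\mathbf 1_U(t,V_t+L_t\kappa)\,dt\le\frac{C(1+\delta^2/h)}{R}.
\end{equation}
\end{enumerate}
\end{Theorem}

\begin{proof}[Sketch of the proof]
We let $\kappa$ be a maximizer, which depends on the whole path of $V$, and reveal $V$ from coarse to fine time scales. For a deterministic $\kappa$, the conditional expectation of the integral would be a martingale in the scale. For a random $\kappa$ there is a drift. It is controlled by the information that a noisy copy of $\kappa$ carries about the current scale of $V$, and Lemma~\ref{L:info} bounds this information over all scales together.
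\end{proof}

\begin{Remark}
The drift in Theorem~\ref{T:noflow} is nonlocal and depends on time; we do not decide whether a flow exists for $F(t,u)=b(u(\cdot))$ when $d\ge2$. Also, Theorem~\ref{T:uniq} does not contain the result of \cite{BM}. That result holds for all initial conditions at once, and on the whole line, where $b(u(\cdot))$ need not be square integrable.
\end{Remark}

In Section~\ref{S:smooth} we derive Theorem~\ref{T:smooth} from a finite-dimensional moment bound. Section~\ref{S:prep} prepares the proof of Theorem~\ref{T:uniq}, and Theorems~\ref{T:uniq} and~\ref{T:noflow} are proved in Section~\ref{S:main}. The moment bound is proved in Section~\ref{S:mom} and the information bound in Section~\ref{S:info}. The Appendix contains elementary estimates of Gaussian kernels.

\smallskip
\textbf{Convention on constants.} The letter $C$ stands for absolute constants, not necessarily the same at each occurrence. They never depend on the dimension, on $(\lambda_k)$ or on $L$. Only in Section~\ref{S:counter} may they depend on $\gamma$ and $C_0$.

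\section{Proof of Theorem~\ref{T:smooth}}\label{S:smooth}

We use the following bound, whose proof is given in Section~\ref{S:mom}.

\begin{Proposition}\label{P:mom}
Let $I=[1,2]$ and $N\in\N$, and write $V$ for the path $(V^1_t,\dots,V^N_t)_{t\in[0,3]}$. Let $\K$ be finite-dimensional, let $L_t\colon\K\to\R^N$ be admissible, and let $\kappa$ be a measurable function of $V$ with $|\kappa|\le\delta$. Let $\varphi\colon I\times\R^N\to\R$ and $f\colon I\times\R^N\to\R^N$ be smooth cylindrical, with $|f|\le1$. Then
\begin{equation}\label{mom1}
\E\int_I\varphi(t,V_t+L_t\kappa)\,dt\le\frac12\log\E\int_Ie^{2\varphi(t,V_t)}\,dt+C(1+\delta^2).
\end{equation}
Moreover, for every $\A\in\sigma(V)$ with $\P(\A)=e^{-p}>0$,
\begin{equation}\label{mom2}
\E\Bigl[\Bigl|\int_I\bigl(f(t,V_t+L_t\kappa)-f(t,V_t)\bigr)\,dt\Bigr|\ \Big|\ \A\Bigr]\le C\delta\sqrt{1+p}.
\end{equation}
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{T:smooth}]
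\textbf{Step 1: smooth functions and $I=[1,2]$.} Let $f$ be smooth cylindrical. Composing $L_t$ with the projection onto the first $N$ coordinates preserves admissibility. The left-hand side of \eqref{smooth} is continuous in $\kappa$. Let $\delta K_m$ be its maximum over the first $m$ points of a dense sequence in the ball $\{|\kappa|\le\delta\}$. Apply \eqref{mom2} on the span of these points, with $\kappa$ the first maximizer and $\A=\{K_m>y\}$. We get $y\le C\sqrt{1+p}$, that is,
\[
\P(K_m>y)\le\exp(1-y^2/C^2).
\]
Letting $m\to\infty$ gives \eqref{smooth}. In the same way, \eqref{mom1} holds with the supremum over $|\kappa|\le\delta$ inside the expectation on the left.

\textbf{Step 2: general intervals.} The process
\[
\widetilde V_t=h^{-1/2}\bigl(V_{a-h+ht}-S_{ht}V_{a-h}\bigr)
\]
has the same form as $V$, with $h\lambda_k$ in place of $\lambda_k$, and is independent of $V_{a-h}$. The family $L_{a-h+ht}$, $t\in[1,2]$, is admissible for $h\Lambda$. Condition on $V_{a-h}$ and apply Step~1 with $\delta/\sqrt h$ in place of $\delta$. This gives \eqref{smooth} for smooth cylindrical $f$. Together with Jensen's inequality it also gives, for smooth cylindrical $\varphi$,
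\begin{equation}\label{entropy}
\E\sup_{|\kappa|\le\delta}\frac1h\int_I\varphi(t,V_t+L_t\kappa)\,dt\le\frac12\log\int e^{2\varphi}\,d\nu+C(1+\delta^2/h).
\end{equation}

\textbf{Step 3: open sets.} Write $U=\bigcup_i\{\chi_i>0\}$ with smooth cylindrical $\chi_i\ge0$. The functions $\varphi_n=1-\exp(-n\sum_{i\le n}\chi_i)$ increase to $\mathbf 1_U$. Apply \eqref{entropy} to $R\varphi_n/2$ and note that $\int e^{R\varphi_n}d\nu\le2$. Monotone convergence shows that the supremum in \eqref{open} is measurable and that \eqref{open} holds.

\textbf{Step 4: Borel functions.} By conditioning on finitely many coordinates, projecting and mollifying, we can approximate $f$ in $\nu$-measure by smooth cylindrical functions $f_n$ with $|f_n|\le1$. By outer regularity of $\nu$, after passing to a subsequence there are open sets $U_n$ with $\nu(U_n)\le e^{-n^2}$ and $|f-f_n|\le1/n$ outside $U_n$. The corresponding bounds \eqref{open} are summable in $n$. Hence almost surely
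\[
\sup_{|\kappa|\le\delta}\int_I|f-f_n|(t,V_t+L_t\kappa)\,dt\to0 .
\]
Let $K_n$ be the variable associated with $f_n$ in Step~2. Then \eqref{smooth} holds with $K=\liminf K_n$, and $\E\exp(K^2/C)\le2$ by Fatou's lemma.
\end{proof}

\section{Preparation steps for proving Theorem~\ref{T:uniq}}\label{S:prep}

Fix a Borel drift with $|B|\le M$, where we may assume $M\ge1$. We study, for fixed $\omega$, the functions $D\in C([0,1];H)$ that satisfy
\begin{equation}\label{diff}
D_t=S_tD_0+\int_0^tS_{t-r}\bigl(B(r,V_r+D_r)-B(r,V_r)\bigr)\,dr .
\end{equation}
For $J=[a,b]$ put $f_J(r,z)=S_{b-r}B(r,z)$ and
\begin{equation}\label{Delta}
\Delta_J:=D_b-S_{b-a}D_a=\int_J\bigl(f_J(r,V_r+D_r)-f_J(r,V_r)\bigr)\,dr .
\end{equation}
Clearly $|\Delta_J|\le2M|J|$. We denote by $\D_l(I)$ the partition of an interval $I$ into $2^l$ equal intervals.

\subsection{Dyadic representation of the difference}

\begin{Lemma}\label{L:rep}
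Let $I=[a,a+h]\subset[0,1]$ and $n\in\N$. There is a deterministic admissible family $(L_t)_{t\in I}$ such that every solution of \eqref{diff} can be written as $D_t=L_t\kappa$, $t\in[a,a+h)$, with
\begin{equation}\label{norm}
|\kappa|^2=2|D_a|^2+\frac2n\sum_{l\ge1}(n+l)^2\sum_{J\in\D_l(I)}|\Delta_J|^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Put $\theta_0=1/2$ and $\theta_l=n/(2(n+l)^2)$ for $l\ge1$, so that $\sum_{l\ge0}\theta_l\le1$. Let $\K$ be the Hilbert sum of copies of $H$ indexed by $0$ and by the intervals $J\in\D_l(I)$, $l\ge1$. For $t\in[a,a+h)$ let $t_l$ be the largest point of $a+2^{-l}h\Z$ not exceeding $t$. Either $t_l=t_{l-1}$ or $[t_{l-1},t_l]\in\D_l(I)$. Define $L_{a+h}=0$ and
\[
L_t\kappa=\sqrt{\theta_0}\,S_{t-a}\kappa_0+\sum_{l\ge1:\ t_l\ne t_{l-1}}\sqrt{\theta_l}\,S_{t-t_l}\kappa_{[t_{l-1},t_l]} .
\]
The Cauchy--Schwarz inequality gives $|L_t\kappa|\le|\kappa|$. Next, $\int_0^\infty|\Lambda^{1/2}S_rv|^2dr\le|v|^2/2$ for $v\in H$. So the $l$-th term, multiplied by $\Lambda^{1/2}$, has $L^2(I;H)$-norm at most $(\theta_l\sum_{J\in\D_l(I)}|\kappa_J|^2)^{1/2}$, and likewise for $l=0$. Summing over $l$ and using Cauchy--Schwarz again, we see that $L$ is admissible.

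Take $\kappa_0=D_a/\sqrt{\theta_0}$ and $\kappa_J=\Delta_J/\sqrt{\theta_l}$ for $J\in\D_l(I)$. Then \eqref{norm} holds, and it is finite because $|\Delta_J|\le2M|J|$. The sum defining $L_t\kappa$ telescopes, and its $l$-th partial sum is $S_{t-t_l}D_{t_l}$. This tends to $D_t$.
\end{proof}

\subsection{Growth over one step}

Let $c_1>0$ be a small absolute constant, chosen below. For large $n$ let $h_n$ be the largest power of $1/2$ such that
\[
h_n\le\frac{c_1}{M^2n^2\log n}.
\]
The \emph{$n$-th grid} consists of the powers of $1/2$ in $[2^{-2n},h_n]$ and the multiples of $h_n$ in $[h_n,1]$. Every interval $[a,a+h]$ between consecutive grid points satisfies $h\le\min(a,h_n)$. For large $n$ there are at most $n^3$ such intervals.

\begin{Lemma}\label{L:step}
For $n\ge n_0(M)$ there is an event $\Omega_n$ with $\P(\Omega_n)\ge1-1/n$ on which the following holds. Let $D$ be any solution of \eqref{diff} and put $R_t=\max(|D_t|,2^{-n})$. If $I=[a,a+h]$ is an interval of the $n$-th grid and $|D_a|\le1/2$, then
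\begin{equation}\label{step}
\sup_{t\in I}|D_t|\le2R_a,\qquad R_{a+h}\le\bigl(1+CM\sqrt{h\log n}\bigr)R_a .
\end{equation}
\end{Lemma}

\begin{proof}
Fix a grid interval $I$ and take $L$ from Lemma~\ref{L:rep}. For $J\in\D_l(I)$, $l\ge0$, apply Theorem~\ref{T:smooth} on $J$ to the function $f_J/M$, the restriction of $L$, and each of the radii $\delta=2^{-m}$, $0\le m\le n$. Let $K_J$ be the maximum of the resulting variables. Then $\E\exp(K_J^2/C)\le2(n+1)$. By Jensen's inequality the same bound holds with $K_J^2$ replaced by its average over $J\in\D_l(I)$. Markov's inequality and a union bound give an absolute constant $C_1$ and an event $\Omega_n$ of probability at least $1-1/n$ on which all these applications of \eqref{smooth} are valid and
\begin{equation}\label{avK}
2^{-l}\sum_{J\in\D_l(I)}K_J^2\le C_1\log n\qquad\text{for all grid intervals $I$ and }0\le l\le3n .
\end{equation}

Work on $\Omega_n$ and write $D_t=L_t\kappa$ as in Lemma~\ref{L:rep}. The trivial bound
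\begin{equation}\label{triv}
\sum_{J\in\D_l(I)}|\Delta_J|^2\le4M^2h^22^{-l}
\end{equation}
and \eqref{norm} give $|\kappa|^2\le1/2+CM^2nh_n^2\le1$ for large $n$. Put $\rho=\max(|\kappa|,2^{-n})$. One of the radii lies in $[\rho,2\rho]$, so \eqref{Delta} and \eqref{smooth} give $|\Delta_J|\le2MK_J\rho\sqrt{|J|}$. By \eqref{avK},
\begin{equation}\label{good}
\sum_{J\in\D_l(I)}|\Delta_J|^2\le4C_1M^2\rho^2h\log n,\qquad 0\le l\le3n .
\end{equation}
In \eqref{norm} we use \eqref{good} for $l\le3n$ and \eqref{triv} for $l>3n$. This yields
\[
|\kappa|^2\le2|D_a|^2+384\,C_1M^2n^2h\rho^2\log n+CM^2n2^{-3n}\le2|D_a|^2+\rho^2/2,
\]
provided that $384\,C_1c_1\le1/4$ and $n$ is large. Hence $\rho\le2R_a$. The first bound in \eqref{step} follows from $|D_t|\le|\kappa|$. The second follows from $|D_{a+h}|\le|D_a|+|\Delta_I|$ and \eqref{good} with $l=0$.
\end{proof}

\section{Proofs of Theorem~\ref{T:uniq} and Theorem~\ref{T:noflow}}\label{S:main}

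\subsection{Uniqueness part of Theorem~\ref{T:uniq}}

\begin{Lemma}\label{L:osgood}
There is $\sigma=\sigma(M)>0$ such that, for almost every $\omega$ and all $0<\delta\le\delta_0(\omega)$, every solution of \eqref{diff} with $|D_0|\le\delta$ satisfies
\[
\sup_{t\le1}|D_t|\le\exp\bigl(-(\log(1/\delta))^\sigma\bigr).
\]
In particular, $D_0=0$ implies $D\equiv0$.
\end{Lemma}

\begin{proof}
By the Borel--Cantelli lemma, almost every $\omega$ belongs to $\Omega_{2^i}$ for all $i\ge i_0(\omega)$. Let $i_1$ be the largest integer with $\delta\le2^{-2^{i_1}-1}$. For $i\le i_1$ define
\[
T_i=\sup\bigl\{t\in[0,1]:\ |D_r|\le2^{-2^i}\text{ for all }r\le t\bigr\}.
\]
These times are nonincreasing in $i$. We claim that, for some $c=c(M)>0$ and after increasing $i_0$ if necessary,
\begin{equation}\label{times}
T_{i-1}\ge\min(1,T_i+c/i),\qquad i_0\le i\le i_1 .
\end{equation}

Put $n=2^i$ and assume $T_i<1$. Since $|D_t|\le2^{-n-1}+2Mt$, we have $T_i\ge2^{-2n}$. At the last point $a\le T_i$ of the $n$-th grid, $R_a=2^{-n}$. The grid intervals that meet $[T_i,T_i+c/i]$ satisfy
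\[
\sum_I\sqrt{|I|}\le5\sqrt{h_n}+\frac{c}{i\sqrt{h_n}} .
\]
As $h_n^{-1/2}\le CMn\sqrt{\log n}$ and $\log n\le i$, it follows that
\[
CM\sqrt{\log n}\sum_I\sqrt{|I|}\le CM^2cn+1\le n/4
\]
for small $c$ and large $n$. Now apply Lemma~\ref{L:step} to these intervals in order, starting from $a$. At each grid point reached, $R\le2^{-n}e^{n/4}\le1/2$. On all the intervals, $|D|\le2^{1-n}e^{n/4}\le2^{-n/2}$. This proves \eqref{times}.

Put $\sigma'=e^{-2/c}$ and $i=\lfloor\sigma'i_1\rfloor$. For small $\delta$ we have $i\ge i_0$ and $\sum_{j=i+1}^{i_1}c/j\ge1$. Then \eqref{times} forces $T_i=1$, so $\sup|D|\le2^{-2^i}$. Since $2^{i_1}\ge\frac14\log(1/\delta)$, the lemma follows with $\sigma=\sigma'/2$.
\end{proof}

\subsection{Existence part of Theorem~\ref{T:uniq}}

\begin{proof}[Proof of Theorem~\ref{T:uniq}]
Replacing $B(t,z)$ by $B(t,z+S_tx)$, we may assume $x=0$. Let $\P_V$ be the law of $V$ on the Polish space $C([0,1];E)$. On this space define the Borel map
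\[
\Gamma(X)_t=X_t-\int_0^tS_{t-r}B(r,X_r)\,dr .
\]
Equation \eqref{mild} reads $\Gamma(X)=V(\omega)$.

Let $\mathcal G$ be a Borel set with $\P_V(\mathcal G)=1$ such that the conclusion of Lemma~\ref{L:osgood} holds when $V$ in \eqref{diff} is replaced by any $X\in\mathcal G$. Let $X\in\mathcal G$, and let $Y$ solve \eqref{mild} with noise path $\Gamma(X)$ and initial condition $y\in H$. Then $D=Y-X$ solves \eqref{diff} with $X$ in place of $V$ and $D_0=y$. So for every noise path in $\Gamma(\mathcal G)$ the solution exists and is unique, and part 2) holds.

In particular, $\Gamma$ is injective on $\mathcal G$. By the Lusin--Souslin theorem \cite[Theorem~15.1]{Ke}, the set $\Gamma(\mathcal G)$ is Borel and the inverse map is Borel on it. Since $B$ is bounded in $H$, Girsanov's theorem provides a law $\P'$ equivalent to $\P_V$ whose image under $\Gamma$ is $\P_V$. Therefore
\[
\P_V(\Gamma(\mathcal G))\ge\P'(\mathcal G)=1,
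\]
and we take $\Omega'=\{V\in\Gamma(\mathcal G)\}$.

Finally, the same argument applies on $[0,T]$ for each $T\le1$. It shows that $X|_{[0,T]}$ is almost surely equal to a Borel function of $V|_{[0,T]}$. Thus $X$ is adapted.
\end{proof}

\subsection{Proof of Theorem~\ref{T:noflow}: non-existence of the flow}\label{S:counter}

The drift will pass a signal from one coordinate to the next as time increases from $0$. Normally the noise destroys this signal by randomizing a phase. A suitable initial condition resets the phase again and again, using a new coordinate each time.

\begin{proof}[Proof of Theorem~\ref{T:noflow}]
\textbf{Step 1: the drift.} Put $\vartheta=(1+\gamma)/(1-\gamma)\ge1$ and
\[
t_j=2^{-j},\qquad \alpha_j=c_2t_j^{1/(1-\gamma)},\qquad n_j=\lceil\eta j2^{j\vartheta}\rceil .
\]
Here $c_2\in(0,1)$ is defined by $\pi2^{1/(1-\gamma)}c_2^{1-\gamma}=1$, and $\eta>0$ will be chosen small. Since $2/(1-\gamma)=1+\vartheta$,
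\begin{equation}\label{nalpha}
C^{-1}j2^{-j}\le n_j\alpha_j^2\le Cj2^{-j}.
\end{equation}
For $j\ge1$ divide $I_j=[t_j,t_{j-1})$ into $n_j$ equal intervals $I_{j,i}$ with left endpoints $t_{j,i}$. Put $k(j)=2j+2$ for $j\ge0$. Let $k(j,i)$ enumerate the odd integers, in the lexicographic order of $(j,i)$. Define $B(0,\cdot)=B(1,\cdot)=0$ and
\[
B(t,z)=\alpha_j^\gamma\sin\Bigl(\frac{z_{k(j)}+z_{k(j,i)}}{\alpha_j}\Bigr)e_{k(j-1)},\qquad t\in I_{j,i}.
\]
This drift has the stated regularity. On each interval $[t_j,1]$ it involves finitely many coordinates and is Lipschitz in $z$.

We have $k(j,i)\le4\eta j2^{j\vartheta}+2j$. Hence $\lambda_{k(j,i)}t_j\le C_0(4\eta j+1)$. Fix $\eta$ so small that
\begin{equation}\label{survive}
\exp(2\lambda_{k(j,i)}t)\le C2^{j/2},\qquad t\le t_{j-1}.
\end{equation}

\textbf{Step 2: the initial condition.} Let $x_{j,i}(\omega)$ be a number of smallest modulus such that the function
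\[
\psi_{j,i}(t)=\alpha_j^{-1}\bigl(V^{k(j)}_t+V^{k(j,i)}_t+e^{-\lambda_{k(j,i)}t}x_{j,i}\bigr)
\]
satisfies $\psi_{j,i}(t_{j,i})\in2\pi\Z$. Then $e^{-\lambda_{k(j,i)}t_{j,i}}|x_{j,i}|\le\pi\alpha_j$. By \eqref{nalpha} and \eqref{survive}, $\sum_ix_{j,i}^2\le Cj2^{-j/2}$. Therefore
\[
x^J=\sum_{j\ge J}\sum_ix_{j,i}e_{k(j,i)}
\]
belongs to $H$, and $|x^J|\to0$ as $J\to\infty$.

For $t\in I_{j,i}$ put $\epsilon_j(t)=\psi_{j,i}(t)-\psi_{j,i}(t_{j,i})$. The variance of $V^k_t-V^k_r$ is at most $|t-r|$. So the part of $\epsilon_j(t)$ coming from $V$ is centred Gaussian with variance at most $2t_j/(n_j\alpha_j^2)\le C/j$. The part coming from $x_{j,i}$ is bounded by $\pi\lambda_{k(j,i)}t_j/n_j\le C2^{-j}$. Thus $\E\epsilon_j(t)^4\le Cj^{-2}$. By the inequalities of Jensen and Markov and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{phase}
\frac1{t_j}\int_{I_j}|\epsilon_j(t)|\,dt\le\frac1{10}\qquad\text{for all large }j .
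\end{equation}

\textbf{Step 3: non-uniqueness.} Consider \eqref{mild} with initial condition $x^J$. The odd coordinates receive no drift, and the coordinate $k(j)$ receives drift only during $I_{j+1}$. Put $d_j=X^{k(j)}_{t_j}-V^{k(j)}_{t_j}$. The equation gives $d_{j-1}=\Phi_j(d_j)$ for $j\ge J$, where
\[
\Phi_j(d)=\alpha_j^\gamma\int_{I_j}e^{-\lambda_{k(j-1)}(t_{j-1}-t)}\sin\Bigl(e^{-\lambda_{k(j)}(t-t_j)}\frac d{\alpha_j}+\epsilon_j(t)\Bigr)\,dt .
\]
Conversely, any sequence with $d_{j-1}=\Phi_j(d_j)$ for all $j\ge J$ defines a solution on $[0,t_{J-1}]$, coordinate by coordinate. This solution extends to $[0,1]$, since the drift is Lipschitz on $[t_{J-1},1]$.

Put $\beta_j=\pi\alpha_j/2$. Note that $\lambda_{k(j)}t_j\to0$. By \eqref{phase} and the choice of $c_2$, for all large $j$,
\[
\pm\Phi_j(\pm\beta_j)\ge\alpha_j^\gamma t_j/2=\beta_{j-1}.
\]
By continuity, $\Phi_j([-\beta_j,\beta_j])\supset[-\beta_{j-1},\beta_{j-1}]$. So if $J$ is large, we can start from any $d_{J-1}\in[-\beta_{J-1},\beta_{J-1}]$ and choose successive preimages $d_j\in[-\beta_j,\beta_j]$. Different values of $d_{J-1}$ give different solutions. This proves part 1).

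\textbf{Step 4: discontinuity.} By Theorem~\ref{T:uniq}, almost surely the solution $X^0$ starting from $0$ is unique on each interval $[0,t_m]$. Let $y$ vanish on the coordinates $k(j)$ and $k(j,i)$ with $j>m$. On $[0,t_m]$ the drift depends on these coordinates only, so the only solution from $y$ on this interval is $X^0_t+S_ty$. After time $t_m$ the drift is Lipschitz. Thus, on one event of full probability, the solution $X^y$ is unique for all finitely supported $y$, and it is continuous in $y$ on each space $\operatorname{span}(e_1,\dots,e_N)$. Any modification almost surely agrees with it at all such $y$ with rational coordinates. If the modification is continuous, it agrees at all finitely supported $y$.

Fix a large $J$ and take the two sequences $(d_j^\pm)$ from Step~3 with $d_{J-1}^\pm=\pm\beta_{J-1}$. For $m\ge J$ put
\[
y^{m,\pm}=\sum_{J\le j\le m}\sum_ix_{j,i}e_{k(j,i)}+e^{\lambda_{k(m)}t_m}(d^\pm_m-d^0_m)e_{k(m)},
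\]
where $d_m^0$ is the coordinate $k(m)$ of $X^0_{t_m}-V_{t_m}$. Since $|d_m^0|\le t_m$, both sequences $y^{m,\pm}$ tend to $x^J$ in $H$. For the solution from $y^{m,\pm}$ we have $d_m=d_m^\pm$, and hence $d_{J-1}=\pm\beta_{J-1}$ for every $m$. So the modification cannot be continuous. This proves part 2).
\end{proof}

\section{Proof of Proposition~\ref{P:mom} (Moment bound)}\label{S:mom}

In this section and the next, $\E$ denotes expectation under $\P_\A=\P(\,\cdot\,|\A)$. For \eqref{mom1} we take $\A=\Omega$ and $p=0$. We regard $V$ as a random element of $\mathcal L=L^2([0,3];\R^N)$, whose norm is $\|\cdot\|$. For a process $\Xi$ on $I=[1,2]$ we write $\av{\Xi}=\E\int_I\Xi(t)\,dt$. Let $\zeta$ be the unit vector in the direction of the integral in \eqref{mom2}, with $\zeta=0$ if the integral vanishes or if we are proving \eqref{mom1}.

For a nonnegative matrix $R$, let $T_Rg(z)$ be the mean of $g(z+R^{1/2}Z)$, where $Z$ is standard Gaussian. Gaussian integration by parts and Bessel's inequality give, for $g$ with values in a Euclidean space,
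\begin{equation}\label{bessel}
\|\nabla(T_Rg)(z)R^{1/2}\|_{HS}^2\le T_R|g|^2(z).
\end{equation}

\subsection{Revealing the noise scale by scale}

Let $(\beta_s)_{s\ge0}$ be a cylindrical Wiener process on $\mathcal L$, independent of $V$. Let $\mathcal C$ be the covariance operator of $V$ under $\P$. Put
\[
O_s=sV+\beta_s,\qquad G_s=\mathcal C(1+s\mathcal C)^{-1},\qquad m_s=G_sO_s .
\]
Under $\P$, the law of $V$ given $O|_{[0,s]}$ is Gaussian with mean $m_s$ and covariance $G_s$. The parameter $s$ is a precision; the time scale that it resolves is
\[
\tau=\tau(s)=s^{-1/2}.
\]
The operator $G_s$ acts on the $k$-th coordinate by a continuous kernel $g_s^k(t,t')$. Put
\[
q_k(s,t)=g^k_s(t,t),\qquad w_k(s,t)=\int_0^3g_s^k(t,t')^2\,dt',\qquad q=\operatorname{diag}(q_k).
\]
For $v\in\R^N$ and a linear map $\Phi$ from $\R^N$ to a Euclidean space, define
\[
|v|_{1/w}^2=\sum_kv_k^2/w_k,\qquad \|\Phi\|_w^2=\sum_kw_k|\Phi e_k|^2 .
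\]
Then $|\Phi v|\le\|\Phi\|_w|v|_{1/w}$. We usually omit the arguments $(s,t)$. The next lemma is proved in the Appendix.

\begin{Lemma}\label{L:kernel}
We have $\partial_sq_k=-w_k$, and $q_k\to0$ as $s\to\infty$. There is an absolute constant $c_0\in(0,1]$ such that for $s\ge1$, $t\in I$, $\phi\in\mathcal L$ and $v\in\R^N$,
\begin{gather}
\tau S_\tau^2\le q/c_0,\label{k1}\\
\int_I|(G_s\phi)(t)|_{1/w}^2\,dt\le\tau\|\phi\|^2/c_0,\label{k2}\\
\int_1^\infty|\partial_sS_{\tau(s)}v|_{1/w}^2\,ds\le C|\Lambda^{1/2}v|^2 .\label{k3}
\end{gather}
\end{Lemma}

For $\theta\in[0,1]$ define
\[
Y^\theta_s(t)=m_s(t)+\theta S_\tau L_t\kappa,\qquad b_s(t)=\bigl(G_s(V-m_s)\bigr)(t).
\]
We use the filtration in $s$ generated by $\beta$, with $V$ (and hence $\kappa$ and $\zeta$) known at $s=0$. Since $\partial_sG_s=-G_s^2$, for fixed $t$ we have
\begin{equation}\label{dY}
dY^\theta_s=\bigl(b_s+\theta\,\partial_sS_\tau L_t\kappa\bigr)\,ds+d\mathcal M_s,
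\end{equation}
where $\mathcal M$ is a continuous martingale with $d\langle\mathcal M^k,\mathcal M^l\rangle=\mathbf 1_{k=l}w_k\,ds$. Under $\P$ the vector $V_t-m_s(t)$ is centred Gaussian with covariance $q$. Thus $Y_s^\theta(t)\to V_t+\theta L_t\kappa$ in probability as $s\to\infty$, under $\P$ and hence under $\P_\A$.

To estimate the effect of the drift $b_s$, we also observe $\kappa$ and $\zeta$ through noise. Let
\[
\xi=(\kappa/\delta,\ \kappa/\delta,\ \zeta)\in\K\times\K\times\R^N,\qquad \widetilde O_r=r\xi+\widetilde\beta_r,
\]
where $\widetilde\beta$ is a Wiener process independent of $(V,\beta)$. Note that $|\xi|^2\le3$. Let $\Y_{s,r}$ be the $\sigma$-field generated by $O|_{[0,s]}$ and $\widetilde O|_{[0,r]}$. Let $r(s)$ be the smallest power of $2$ such that
\begin{equation}\label{rs}
r(s)\ge4c_0^{-1}\max(1,\delta^2/\tau),
\end{equation}
and put
\[
a_s=\E[V\,|\,\Y_{s,r(s)}]-m_s .
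\]
The following lemma is the key step. It is proved in Section~\ref{S:info}.

\begin{Lemma}[Information bound]\label{L:info}
We have
\[
\int_0^\infty\min(1,\tau/\delta^2)\,\E\|a_s\|^2\,ds\le C(1+p).
\]
\end{Lemma}

Define
\[
\eps_1(s)^2=\tau\,\E\|a_s\|^2,\qquad \eps_2(s)^2=\av{|\partial_sS_\tau L_t\kappa|_{1/w}^2},\qquad \eps=\eps_1+\eps_2 .
\]
By \eqref{k3}, admissibility and Lemma~\ref{L:info}, for every $s_*\ge1$,
\begin{equation}\label{eps}
\int_1^\infty\eps_2^2\,ds\le C\delta^2,\qquad \int_{s_*}^\infty\eps^2\,ds\le C(1+p)\max(\tau(s_*),\delta^2).
\end{equation}

\begin{Lemma}\label{L:dec}
Let $(\mathbb V,\eta)$ be one of the pairs $(\R,1)$, $(\R^N,\zeta)$ and $(\K\otimes\R^N,(\kappa/\delta)\otimes\zeta)$. Let $\Phi(t,z)\colon\R^N\to\mathbb V$ be a deterministic bounded measurable family of linear maps. Then for $s\ge1$ and $\theta\in[0,1]$,
\[
\Bigl|\av{\langle\eta,(T_{q/4}\Phi)(Y_s^\theta)\,b_s\rangle}\Bigr|\le C\eps_1(s)\,\av{(T_{q/4}\|\Phi\|_w^2)(Y^\theta_s)}^{1/2}.
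\]
\end{Lemma}

\begin{proof}
Put $r=r(s)$ and write $\widetilde O_r/r=\xi+r^{-1/2}(Z_1,Z_2,Z_3)$. The $Z_i$ are independent standard Gaussian vectors, independent of $(V,\beta)$. Define
\[
Y'=m_s(t)+\theta S_\tau L_t(\kappa+\delta r^{-1/2}Z_1),\qquad R=q/4-\theta^2\delta^2r^{-1}S_\tau L_tL_t^*S_\tau .
\]
By \eqref{k1} and \eqref{rs}, $R\ge0$. For any bounded $g$, averaging $T_Rg(Y')$ over $Z_1$ gives $T_{q/4}g(Y^\theta_s)$. Let $\eta'$ be obtained from $\eta$ by replacing $\kappa/\delta$ with $\kappa/\delta+r^{-1/2}Z_2$ and $\zeta$ with $\zeta+r^{-1/2}Z_3$. Both $Y'$ and $\eta'$ are $\Y_{s,r}$-measurable. Averaging over the $Z_i$, and then conditioning on $\Y_{s,r}$, we get
\[
\E\langle\eta,T_{q/4}\Phi(Y^\theta_s)b_s\rangle=\E\langle\eta',T_R\Phi(Y')b_s\rangle=\E\langle\eta',T_R\Phi(Y')(G_sa_s)(t)\rangle .
\]
For $y\in\mathbb V$, the average of $\langle\eta',y\rangle^2$ over $(Z_2,Z_3)$ is at most $4|y|^2$. Indeed, each of the perturbed vectors has second moment matrix at most twice the identity. By the Cauchy--Schwarz and Jensen inequalities, the modulus of the last expectation is therefore at most
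\[
2\bigl(\E\,T_{q/4}\|\Phi\|_w^2(Y^\theta_s)\bigr)^{1/2}\bigl(\E|(G_sa_s)(t)|_{1/w}^2\bigr)^{1/2}.
\]
It remains to integrate over $t\in I$ and use \eqref{k2}.
\end{proof}

\subsection{Summation over the scales}

\begin{Lemma}\label{L:ito}
Let $g$ be smooth cylindrical, and let $\Theta$ be a real function that is smooth near the closed convex hull of the range of $g$. Put $u=T_{q/2}g(t,\cdot)$ and $\Psi(s)=\av{T_{q/2}(\Theta\circ u)(Y^\theta_s)}$. Then $\Psi$ is locally absolutely continuous, and for almost all $s\ge1$,
\[
\Bigl|\Psi'(s)-\tfrac14\av{T_{q/2}\bigl(\textstyle\sum_kw_k\nabla^2\Theta(u)[\partial_ku,\partial_ku]\bigr)(Y_s^\theta)}\Bigr|
\le C\eps(s)\av{T_{q/2}\|\nabla(\Theta\circ u)\|_w^2(Y_s^\theta)}^{1/2}.
\]
Moreover, $\Psi(s)\to\av{\Theta(g(t,V_t+\theta L_t\kappa))}$ as $s\to\infty$.
\end{Lemma}

\begin{proof}
Let $\Delta_w=\sum_kw_k\partial_k^2$ and $\psi=T_{q/2}(\Theta\circ u)$. Since $\partial_sT_{q/2}=-\frac14\Delta_wT_{q/2}$,
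\[
\partial_s\psi+\tfrac12\Delta_w\psi=\tfrac14T_{q/2}\bigl(\Delta_w(\Theta\circ u)-\nabla\Theta(u)\Delta_wu\bigr)=\tfrac14T_{q/2}\sum_kw_k\nabla^2\Theta(u)[\partial_ku,\partial_ku].
\]
By It\^o's formula and \eqref{dY}, the remaining term in $\Psi'$ is $\av{\nabla\psi(Y_s^\theta)(b_s+\theta\,\partial_sS_\tau L_t\kappa)}$. We bound the part with $b_s$ by Lemma~\ref{L:dec} with $\Phi=T_{q/4}\nabla(\Theta\circ u)$, and the other part by Cauchy--Schwarz. The limit follows by bounded convergence.
\end{proof}

\begin{proof}[Proof of \eqref{mom1}]
Apply Lemma~\ref{L:ito} with $g=e^\varphi$, $\Theta=\log$ and $\theta=1$. With $\iota(s)^2=\av{T_{q/2}\|\nabla\log u\|_w^2(Y_s^1)}$ it gives
\[
\Psi'\le-\iota^2/4+C\eps\iota\le C\eps^2 .
\]
By \eqref{eps}, the left-hand side of \eqref{mom1} is at most $\Psi(1)+C(1+\delta^2)$. By Jensen's inequality, $\Psi(1)\le\av{\log T_qe^\varphi(Y_1^1)}$. The Cameron--Martin formula and Cauchy--Schwarz give
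\[
T_qe^\varphi(z+v)\le\bigl(T_qe^{2\varphi}(z)\bigr)^{1/2}\exp(|q^{-1/2}v|^2/2).
\]
We use this with $z=m_1(t)$ and $v=S_1L_t\kappa$, for which $|q^{-1/2}v|^2\le\delta^2/c_0$ by \eqref{k1}. As $\A=\Omega$, we have $\E\,T_qe^{2\varphi}(m_1(t))=\E e^{2\varphi(t,V_t)}$. One more application of Jensen's inequality gives \eqref{mom1}.
\end{proof}

\begin{proof}[Proof of \eqref{mom2}]
Since $|f|\le1$, we may assume $\delta^2(1+p)\le1$. Define $1\le s_0\le s_1$ by $\tau(s_0)=1/(1+p)$ and $\tau(s_1)=\delta^2$. By \eqref{eps} and Lemma~\ref{L:info},
\begin{equation}\label{three}
\int_{s_0}^\infty\eps^2\,ds\le C,\qquad \int_{s_1}^\infty\eps^2\,ds\le C\delta^2(1+p),\qquad \int_0^{s_1}\E\|a_s\|^2\,ds\le C(1+p).
\end{equation}
Put $u=T_{q/2}f(t,\cdot)$ and $f_s=T_qf(t,\cdot)=T_{q/2}u$.

\textbf{Step 1: a square function estimate.} Let
\[
\iota_\theta(s)^2=\av{T_{q/2}\|\nabla u\|_w^2(Y_s^\theta)}.
\]
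Lemma~\ref{L:ito} with $g=f$ and $\Theta=|\cdot|^2$ gives $\Psi'\ge\iota_\theta^2/2-C\eps\iota_\theta\ge\iota_\theta^2/4-C\eps^2$. Since $0\le\Psi\le1$, the first bound in \eqref{three} yields
\begin{equation}\label{square}
\int_{s_0}^\infty\iota_\theta^2\,ds\le C,\qquad\theta\in[0,1].
\end{equation}

\textbf{Step 2: scales $\tau\le\delta^2$.} Let $F_\theta(s)=\av{\langle\zeta,f_s(Y^\theta_s)\rangle}$. The left-hand side of \eqref{mom2} equals $F_1(\infty)-F_0(\infty)$. As $\partial_sf_s+\frac12\Delta_wf_s=0$, It\^o's formula gives
\begin{equation}\label{Fprime}
F_\theta'(s)=\av{\langle\zeta,\nabla f_s(Y_s^\theta)b_s\rangle}+\theta\av{\langle\zeta,\nabla f_s(Y_s^\theta)\,\partial_sS_\tau L_t\kappa\rangle}.
\end{equation}
By Lemma~\ref{L:dec} with $\Phi=T_{q/4}\nabla u$, the first term is at most $C\eps_1\iota_\theta$ in modulus. The second is at most $\eps_2\iota_\theta$ in modulus. By \eqref{three} and \eqref{square},
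\begin{equation}\label{fine}
|F_\theta(\infty)-F_\theta(s_1)|\le C\delta\sqrt{1+p}.
\end{equation}

\textbf{Step 3: scales $\delta^2\le\tau\le1/(1+p)$.} Here we use the cancellation between $\theta=1$ and $\theta=0$. Identify $\K\otimes\R^N$ with the linear maps $\K\to\R^N$, under the Hilbert--Schmidt norm. For $v\in\R^N$ let
\[
\Phi(t,z)v=\delta\,\nabla(T_{q/4}\partial_vu)(z)\,S_\tau L_t .
\]
With $\eta=(\kappa/\delta)\otimes\zeta$ we have
\[
\bigl\langle\zeta,(\nabla f_s(Y^1_s)-\nabla f_s(Y^0_s))b_s\bigr\rangle=\int_0^1\bigl\langle\eta,T_{q/4}\Phi(Y^\theta_s)b_s\bigr\rangle\,d\theta .
\]
By \eqref{k1} and \eqref{bessel}, $\|\Phi\|_w^2\le C\delta^2\tau^{-1}T_{q/4}\|\nabla u\|_w^2$. So \eqref{Fprime} and Lemma~\ref{L:dec} give
\[
|F_1'(s)-F_0'(s)|\le C\delta\bigl(\E\|a_s\|^2\bigr)^{1/2}\int_0^1\iota_\theta(s)\,d\theta+\eps_2(s)\iota_1(s).
\]
By \eqref{eps}, \eqref{three} and \eqref{square},
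\begin{equation}\label{coarse}
\int_{s_0}^{s_1}|F_1'-F_0'|\,ds\le C\delta\sqrt{1+p}.
\end{equation}

\textbf{Step 4: the largest scale.} By \eqref{k1} and \eqref{bessel}, the operator norm of $\nabla f_s\,S_\tau$ is at most $(c_0\tau)^{-1/2}$. Hence $|F_1(s_0)-F_0(s_0)|\le C\delta\sqrt{1+p}$. Together with \eqref{fine} and \eqref{coarse}, this proves \eqref{mom2}.
\end{proof}

\section{Proof of Lemma~\ref{L:info} (Information bound)}\label{S:info}

We first recall a classical identity of filtering theory \cite{Du}. Let $U$ be a square integrable random element of a separable Hilbert space, and let $\mathcal Z$ be the $\sigma$-field generated by a random element of a Polish space. Let $O_s=sU+\beta_s$, where the cylindrical Wiener process $\beta$ is independent of $(U,\mathcal Z)$. If $\varpi$ is the conditional law of $U$ given $\mathcal Z$, then the conditional law of $O|_{[0,s]}$ has density
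\[
\ell_s=\int\exp\bigl(\langle v,O_s\rangle-s|v|^2/2\bigr)\,\varpi(dv)
\]
with respect to Wiener measure. Put $\widehat U_s=\E[U\,|\,\mathcal Z,O|_{[0,s]}]$. The formulas of Bayes and It\^o give
\begin{equation}\label{filter}
\log\ell_s=\int_0^s\langle\widehat U_{s'},dO_{s'}\rangle-\frac12\int_0^s|\widehat U_{s'}|^2ds',\qquad \E\log\ell_s=\frac12\int_0^s\E|\widehat U_{s'}|^2\,ds' .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{L:info}]
Define
\[
n(s,r)=\E\bigl\|\E[V|\Y_{s,r}]\bigr\|^2,\qquad \widetilde n(s,r)=\E\bigl|\E[\xi|\Y_{s,r}]\bigr|^2,\qquad a_s^0=\E[V|\Y_{s,0}]-m_s .
\]
The function $\widetilde n$ is nondecreasing in each variable and takes values in $[0,3]$. By orthogonality,
\begin{equation}\label{orth}
\E\|a_s\|^2=\E\|a_s^0\|^2+n(s,r(s))-n(s,0).
\end{equation}

\textbf{Step 1: the effect of conditioning on $\A$.} Apply \eqref{filter} to $U=V$ with trivial $\mathcal Z$, once under $\P_\A$ and once under $\P$. In the second case $\widehat U=m$. Subtract the two log-densities and take the expectation under $\P_\A$. We find, as in \cite{Vd}, that the relative entropy of the two laws of $O|_{[0,s]}$ equals $\frac12\int_0^s\E\|a^0_{s'}\|^2ds'$. The density of the first law with respect to the second is at most $e^p$. Hence
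\begin{equation}\label{infoA}
\int_0^\infty\E\|a_s^0\|^2\,ds\le2p .
\end{equation}

\textbf{Step 2: exchanging the two observations.} Let $\mathcal H(s,r)$ be the relative entropy of the law of $(O|_{[0,s]},\widetilde O|_{[0,r]})$ under $\P_\A$ with respect to the product of Wiener measures. We compute it by the chain rule in both orders, using \eqref{filter} with $\mathcal Z$ generated by the other observation. This shows that it is finite and that
\[
\mathcal H(s,r)=\mathcal H(0,r)+\frac12\int_0^sn(s',r)\,ds'=\mathcal H(s,0)+\frac12\int_0^r\widetilde n(s,r')\,dr' .
\]
Computing $\mathcal H(s_2,r)-\mathcal H(s_1,r)-\mathcal H(s_2,0)+\mathcal H(s_1,0)$ in the two ways, we obtain for any $s_1<s_2$ and $r>0$
\begin{equation}\label{rect}
\frac1r\int_{s_1}^{s_2}\bigl(n(s,r)-n(s,0)\bigr)\,ds=\int_0^1\bigl(\widetilde n(s_2,\theta r)-\widetilde n(s_1,\theta r)\bigr)\,d\theta .
\end{equation}

\textbf{Step 3: telescoping.} The function $r(s)$ is a nondecreasing step function. Let it equal $r_j$ on $(\sigma_j,\sigma_{j+1})$, where $0=\sigma_0<\sigma_1<\dots$ and $\sigma_j\to\infty$. By \eqref{rect} and the monotonicity of $\widetilde n$ in its second variable,
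\[
\int_0^\infty\frac{n(s,r(s))-n(s,0)}{r(s)}\,ds\le\int_0^1\sum_{j\ge0}\bigl(\widetilde n(\sigma_{j+1},\theta r_{j+1})-\widetilde n(\sigma_j,\theta r_j)\bigr)\,d\theta\le3 .
\]
Together with \eqref{orth}, \eqref{infoA} and $r(s)\ge1$, this gives
\[
\int_0^\infty\frac{\E\|a_s\|^2}{r(s)}\,ds\le2p+3 .
\]
Finally, $1/r(s)\ge(c_0/8)\min(1,\tau/\delta^2)$ by the definition of $r(s)$.
\end{proof}

\appendix
\section{Proofs of Gaussian kernel estimates}

\begin{proof}[Proof of Lemma~\ref{L:kernel}]
We work in one coordinate, omit the index $k$, and put $\mu=(\lambda^2+s)^{1/2}$. Let $(\gamma_i,\phi_i)$ be the eigenvalues and eigenfunctions of $\mathcal C$. By Mercer's theorem,
\[
q=\sum_i\frac{\gamma_i}{1+s\gamma_i}\phi_i(t)^2,\qquad w=\sum_i\frac{\gamma_i^2}{(1+s\gamma_i)^2}\phi_i(t)^2 .
\]
Thus $\partial_sq=-w$, and $q\to0$ as $s\to\infty$.

We have $\mathcal C=\mathcal J\mathcal J^*$, where $\mathcal J\phi(t)=\int_0^te^{-\lambda(t-r)}\phi(r)\,dr$. If $\lambda>0$, then $\|\mathcal J\|\le1/\lambda$. So in all cases $\|G_s\|\le\mu^{-2}$. Further, for $\chi\in C_c^\infty(0,3)$ we have $\mathcal C(-\chi''+\lambda^2\chi)=\chi$, and hence $G_s(-\chi''+\mu^2\chi)=\chi$. Therefore
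\[
|\chi(t)|\le w^{1/2}\,\|{-\chi''}+\mu^2\chi\| .
\]
Fix $\chi_0\in C_c^\infty(-1,1)$ with $\chi_0(0)=1$. For $t\in[1,2]$ and $s\ge1$ we may take $\chi=\chi_0(\mu(\cdot-t))$. This gives, for an absolute $c_0\in(0,1]$,
\begin{equation}\label{wlow}
w\ge c_0\mu^{-3},\qquad q=\int_s^\infty w\,ds'\ge c_0\mu^{-1}.
\end{equation}

Now note that $1\le\mu\tau\le1+\lambda\tau$. The upper bound gives $\mu\tau e^{-2\lambda\tau}\le1$, and \eqref{k1} follows from \eqref{wlow}. The lower bound gives $\mu^3\|G_s\|^2\le\tau$, and \eqref{k2} follows as well. Finally, $\partial_se^{-\lambda\tau}=\frac12\lambda\tau^3e^{-\lambda\tau}$ and $|ds|=2\tau^{-3}d\tau$. Hence
\[
\int_1^\infty\frac{(\partial_se^{-\lambda\tau})^2}{w}\,ds\le\frac1{2c_0}\int_0^1\lambda^2(1+\lambda\tau)^3e^{-2\lambda\tau}\,d\tau\le C\lambda,
\]
which is \eqref{k3}.
\end{proof}

\end{document}
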